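\documentclass[12pt,a4paper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\BC}{BC}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\FT}{\mathfrak{F}}
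\newcommand{\kac}{k^{\mathrm{ac}}}
\newcommand{\Fl}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\RGc}{R\Gamma_{\mathrm{c}}}
\newcommand{\Hc}{H_{\mathrm{c}}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\newcommand{\cf}{\textit{cf.\ }}

\begin{document}

\title{Weil groups of division algebras\\ and the local Langlands correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{2020 \textit{Mathematics Subject Classification}.
Primary: 11S37; Secondary: 11S31, 14G45.}

\begin{abstract}
We attach a Weil group $W_D$ to the division algebra $D$ of invariant $1/n$
over a non-archimedean local field $K$.
It is an extension of $D^{\times}$ by the Galois group of a Laurent series field.
We prove that $W_D$ and the Weil group of $K$ have equivalent categories of
representations, with torsion or $\ell$-adic coefficients.
Under this equivalence, the local Langlands correspondence for $D^{\times}$
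becomes inflation along the homomorphism $W_D \to D^{\times}$.
The equivalence is a case of a general one,
given by a Euclidean algorithm on the Fargues--Fontaine curve.
\end{abstract}

\section{Introduction}
We fix a non-archimedean local field $K$,
and write $k$ for its residue field and $p$ for the characteristic of $k$.
We also fix a prime $\ell \neq p$.
For $n \geq 1$, let $\Sigma_n$ be the one-dimensional formal $\cO_K$-module
of height $n$ over an algebraic closure $\kac$ of $k$, with a coordinate $t$.
Its quasi-isogenies form the multiplicative group of
the central division algebra $D$ of invariant $1/n$ over $K$.
They act on the completed perfection of $F=\kac((t))$.
Let $W_D$ be the group of all lifts of these automorphisms
to a completed algebraic closure of $F$.
Then we have an exact sequence
\begin{equation}\label{eq:intro}
 1 \longrightarrow \Gal(F^{\mathrm{sep}}/F) \longrightarrow W_D
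 \longrightarrow D^{\times} \longrightarrow 1 .
\end{equation}
If $n=1$, Lubin--Tate theory and the theory of fields of norms \cite{Win}
identify $W_D$ with the Weil group $W_K$,
and the surjection in \eqref{eq:intro} with the reciprocity map.
If $n \geq 2$, the known relation between $W_K$ and $D^{\times}$ has a different form.
It is a matching of representations,
realized in the cohomology of the Lubin--Tate tower
(\cf \cite{Car}, \cite{HT}, \cite{Boy}, \cite{Dat}).
Imai and Tsushima \cite{IT} describe this matching for
the primitive two-dimensional representations of conductor three.
Already there, a representation of dimension $2$ is matched with
one of dimension $\lvert k \rvert +1$,
so that no homomorphism between the two groups can induce it.

In this paper, we show that the homomorphism in \eqref{eq:intro}
nevertheless gives the correspondence for every $n$,
because $W_D$ and $W_K$ have the same representations.
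We construct an equivalence of abelian categories
\[
 \Psi_n \colon \Rep_{\Lambda}(W_D) \xrightarrow{\ \sim\ } \Rep_{\Lambda}(W_K)
\]
of all smooth representations over any $W(\Fl)$-algebra $\Lambda$
killed by a power of $\ell$ (Theorem \ref{Morita}).
It induces an equivalence for $\ell$-adic representations.
There is no condition on $K$, $p$, $n$ or the ramification.
We then prove that an irreducible $\ell$-adic representation $\sigma$ of $W_K$
corresponds to a representation of the quotient $D^{\times}$
if and only if $\dim \sigma$ divides $n$.
In that case $\Psi_n$ is given by the local Langlands and
Jacquet--Langlands correspondences (Theorem \ref{LLC}).

This has two consequences.
First, it classifies the irreducible $D^{\times}$-equivariant
$\ell$-adic local systems on the punctured formal group.
The ramified ones are in bijection with the integral supercuspidal representations of
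$\mathit{GL}_m(K)$ for all $m$ not dividing $n$ (Corollary \ref{classif}).
Thus the formal group of height two already carries
the supercuspidal representations of every $\mathit{GL}_m(K)$.
Second, it gives a reciprocity law with torsion coefficients.
The representations of $D^{\times}$ on modules of finite length form
an explicit full subcategory of those of $W_K$ (Corollary \ref{recip}).
For $n=1$, this is the subcategory of abelian representations.

Our equivalence holds for a larger family of groups.
If $n=ab$ with $a$ and $b$ coprime, then $D=A \otimes_K B$
for division algebras $A$ and $B$ of degrees $a$ and $b$.
Let $W_{a,b}$ be the inverse image of $A^{\times}B^{\times}$ in $W_D$.
We show that a Fourier transform gives an equivalence between
the representations of $W_{a,a+b}$ and those of $W_{a,b}$.
The Euclidean algorithm then leads from any $W_{a,b}$ to $W_{1,1}=W_K$.

The paper is organized as follows.
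In Section \ref{Wgp}, we define the groups.
We show that $W_D$ contains the Weil group of every extension of $K$ of degree $n$,
and that it is not isomorphic to $W_K$ if $K$ is $p$-adic and $n \geq 2$.
In Section \ref{Ext}, we describe $W_{a,a+b}$
by extensions of vector bundles on the Fargues--Fontaine curve.
In Section \ref{Four}, we recall the Fourier transform and prove two vanishing results.
In Section \ref{Mor}, we deduce the equivalence.
Up to this point all the arguments are local.
In Section \ref{LLCsec}, we compare $\Psi_n$ with
the cohomology of the Lubin--Tate tower.
There we use a theorem of Boyer,
so we do not claim a new proof of the local Langlands correspondence.

We add some comments on related work.
Iterated Fourier transforms were used by
Drinfeld \cite{Dri} and Laumon \cite{LauGL} to construct automorphic sheaves.
A model for one step of our equivalence is
Laumon's local Fourier transform \cite{LauF} in equal characteristic,
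which Henniart \cite{Hen} applied to the numerical Langlands correspondence.
The closest work is that of Ansch\"{u}tz and Le Bras \cite{ALB}.
They define the Fourier transform for Banach--Colmez spaces and prove its inversion.
They compute the rank of the transform in our case $a=b=1$,
relate it to formal degrees for the quaternion algebra,
and point to an inductive construction in the style of Laumon.
The idea of iterating this transform is therefore theirs.
The stack of extensions in Section \ref{Ext} appears for $a=1$ in \cite{BMR},
in connection with the special fiber of the Lubin--Tate space.
What we add is that, on the punctured spaces,
each step is an exact equivalence for all sheaves, with no cuspidality assumption,
and that the steps exist for all coprime pairs $(a,b)$.

\subsection*{Notation}
We put $q=\lvert k \rvert$ and choose a uniformizer $\varpi$ of $K$.
We write $K_n$ for the unramified extension of $K$ of degree $n$.
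Let $C$ be a completed algebraic closure of $F=\kac((t))$.
All v-stacks are over $\ast=\Spd \kac$.
A locally profinite group and its associated v-sheaf are denoted by the same letter.

We put $R_0=W(\Fl)$, and take an algebraic closure $\bL$ of $R_0[1/\ell]$
and a square root of $q$ in $\bL$.
We fix a non-trivial smooth character $\psi \colon K \to R_0^{\times}$.
The letter $\Lambda$ denotes an $R_0$-algebra killed by a power of $\ell$.
For a locally profinite group $G$, let $\Rep_{\Lambda}(G)$ be
the category of its smooth representations on $\Lambda$-modules.
An $\ell$-adic representation of $G$ means a representation $T \otimes_R \bL$,
where $R$ is the ring of integers of a finite extension of $R_0[1/\ell]$ in $\bL$,
and $T$ is a finitely generated $R$-module with an action of $G$
which is smooth on each $T/\ell^m T$.
In particular, it has a stable lattice.
An irreducible smooth representation of $D^{\times}$,
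or a supercuspidal representation of $\mathit{GL}_m(K)$,
is called integral if its central character takes values in the $\ell$-adic units.

For a small v-stack $Y$, we write $D^+(Y)$ for
$D^+_{\text{\'et}}(Y,\Lambda)$ of \cite{Sch}.
All functors on these categories are derived.
We use the base change and projection formulas for $f_!$,
and the smooth base change for $f_*$ (\cf \cite[\S 22, \S 23]{Sch}).
For a v-sheaf of vector spaces $V$, the complement of the zero section
is denoted by $V^*$.

\section{Weil group of division algebra}\label{Wgp}
For a perfectoid space $S$ over $\kac$, let $X_S$ be
the Fargues--Fontaine curve attached to $S$ and $K$.
For $\lambda \in \mathbb{Q}$, let $\cO(\lambda)$ be the standard bundle of slope $\lambda$.
Let $\BC(\cO(\lambda))$ be the v-sheaf $S \mapsto H^0(X_S,\cO(\lambda))$.
If $\lambda<0$, let $\BC(\cO(\lambda)[1])$ be the v-sheaf
$S \mapsto H^1(X_S,\cO(\lambda))$.
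We use the following facts from \cite{FF} and \cite[\S II.2, \S III.4]{FS}.
\begin{itemize}
\item[(F1)]
Over a geometric point, every vector bundle is a direct sum of
the stable bundles $\cO(\lambda)$, and
$\Hom(\cO(\lambda),\cO(\mu))=0$ if $\lambda>\mu$.
The algebra $\End(\cO(\lambda))$ is the central division algebra of invariant $\lambda$.
\item[(F2)]
A vector bundle on $X_S$ which is isomorphic to $\cO(\lambda)$
at all geometric points of $S$ is so pro-\'{e}tale locally on $S$.
The automorphism sheaf of $\cO(\lambda)$ is $\End(\cO(\lambda))^{\times}$.
We have $\BC(\cO)=K$, and every class in $H^1(X_S,\cO)$ vanishes pro-\'{e}tale locally.
\item[(F3)]
The sheaf $\BC(\cO(1/n))$ is the universal cover
$\Spd \kac[[t^{1/p^{\infty}}]]$ of $\Sigma_n$, compatibly with the action of $D^{\times}$.
Its base change to $C$ is the perfectoid open unit disc.
\item[(F4)]
The morphism $\BC(\cO(-1/n)[1]) \to \ast$ is representable in locally spatial diamonds,
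partially proper and cohomologically smooth of dimension one.
Its base change to $C$ is $\mathbb{A}^1_{C^{\sharp}}/K_n$,
where $C^{\sharp}$ is an untilt of $C$ over $K_n$.
\end{itemize}

\subsubsection*{Definition of $Y(G)$, $W(G)$ and $W_D$}

Let $G$ be a closed subgroup of $D^{\times}$. We put
\[
 Y(G)=\bigl[ \BC(\cO(1/n))^* /G \bigr] =[\Spd F/G].
\]
Let $W(G)$ be the group of automorphisms of $\Spa C$ over $\kac$
which lift the action of an element of $G$ on $\Spd F$.
It is an extension of $G$ by $\Gal(F^{\mathrm{sep}}/F)$.
We put $W_D=W(D^{\times})$.

The fiber product $\Spa C \times_{Y(G)} \Spa C$ is a
$\Gal(F^{\mathrm{sep}}/F)$-torsor over $G \times \Spa C$.
Since $C$ is algebraically closed,
it is the product of $\Spa C$ with a locally profinite set,
and the points of this set are the elements of $W(G)$.
This makes $W(G)$ a locally profinite group, proper over $G$, and gives
$Y(G)=[\Spa C/W(G)]$.
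By descent, the heart of $D^+(Y(G))$ is $\Rep_{\Lambda}(W(G))$.

If $n=1$, then $Y(K^{\times})$ is the space $\mathrm{Div}^1$ of
degree one divisors on the curve, and $W(K^{\times})=W_K$.
The projection $W_K \to K^{\times}$ is the reciprocity map or its inverse,
according to conventions (\cf \cite[\S II.2.1, \S IV.7]{FS}).

\begin{prop}\label{subW}
\begin{enumerate}
\item For a subfield $E \subset D$ of degree $n$ over $K$,
the subgroup $W(E^{\times})$ of $W_D$ is isomorphic to the Weil group $W_E$.
\item If $K$ has characteristic zero and $n \geq 2$,
the topological groups $W_D$ and $W_K$ are not isomorphic.
\end{enumerate}
\end{prop}
\begin{proof}
The action of $\cO_E$ makes $\Sigma_n$ a formal $\cO_E$-module of height one.
Hence the first claim is the case of height one over $E$.

Let $\mathfrak{p}_D$ be the maximal ideal of $\cO_D$.
For $j \geq 1$, we put $G_j=\varpi^{\mathbb{Z}}(1+\mathfrak{p}_D^j)$.
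The index of $W(G_j)$ in $W_D$ is $n(q^n-1)q^{n(j-1)}$.
We take $E$ totally ramified.
Then $W(G_j) \cap W_E$ is the Weil group of an extension of $E$ of degree $n(q-1)q^{j-1}$.
A continuous homomorphism $W(G_j) \to \mathbb{F}_p$
which is trivial on this subgroup factors through $G_j$.
The number of generators of $G_j$ is bounded independently of $j$,
because $D^{\times}$ is a $p$-adic Lie group.
By local class field theory, we obtain
\[
 \dim \Hom(W(G_j),\mathbb{F}_p)=O(q^j).
\]
On the other hand, $\dim \Hom(U,\mathbb{F}_p) \geq [W_K:U]$
for every open subgroup $U$ of finite index in $W_K$.
This proves the second claim.
\end{proof}

\subsubsection*{Definition of $G_{a,b}$, $Y_{a,b}$, $W_{a,b}$ and $\nu$}

Let $a$ and $b$ be coprime positive integers, and take $n=ab$.
We can write $D=A \otimes_K B$ with central division subalgebras
$A$ and $B$ of degrees $a$ and $b$.
This decomposition is unique up to conjugation by the Skolem--Noether theorem.
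We put
\[
 G_{a,b}=A^{\times}B^{\times} \subset D^{\times}, \quad
 Y_{a,b}=Y(G_{a,b}), \quad W_{a,b}=W(G_{a,b}).
\]
Let $\nu \colon W_{a,b} \to K^{\times}$ be
the homomorphism induced by the reduced norm of $D$.
The subgroup $I_{a,b}=\nu^{-1}(\cO_K^{\times})$ is compact and open,
and $\nu$ induces $W_{a,b}/I_{a,b} \simeq K^{\times}/\cO_K^{\times}$.
We note that
\[
 W_{a,b}=W_{b,a}, \quad W_{1,n}=W_D, \quad W_{1,1}=W_K .
\]

\section{Extension of stable bundles}\label{Ext}

\subsubsection*{Definition of $\cE_i$, $\cH$, $V$ and $V^{\vee}$}

We keep $a$ and $b$ as above, and choose integers $c$ and $d$ with $ad-bc=1$.
We put
\[
 \lambda_1=\frac{c}{a}, \quad \lambda_2=\frac{d}{b}, \quad
 \lambda_3=\frac{c+d}{a+b}, \quad \cE_i=\cO(\lambda_i).
\]
Then $\lambda_1<\lambda_3<\lambda_2$.
The bundle $\cH=\sHom(\cE_1,\cE_2)$ is isomorphic to $\cO(1/ab)$,
and $\End(\cH)=\End(\cE_1)^{\mathrm{op}} \otimes_K \End(\cE_2)$.
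Hence we may identify
\[
 G_{a,b}=(\Aut \cE_1 \times \Aut \cE_2)/K^{\times}.
\]
We put
\[
 V=\BC(\cH), \quad V^{\vee}=\BC(\cH^{\vee}[1]).
\]
Then $Y_{a,b}=[V^*/G_{a,b}]$.
The sheaf $V^{\vee}$ classifies the extensions of $\cE_2$ by $\cE_1$,
and equally the extensions of $\cH$ by $\cO$.
Since $a(c+d)-(a+b)c=1$,
the pair $(\cE_1,\cE_3)$ describes $Y_{a,a+b}$ in the same way.

The next lemma is the analogue of a standard fact on elliptic curves.

\begin{lem}\label{Farey}
Over a geometric point, the following hold.
\begin{enumerate}
\item A non-split extension of $\cE_2$ by $\cE_1$ is isomorphic to $\cE_3$.
\item A non-zero homomorphism $\cE_1 \to \cE_3$ is injective,
and its cokernel is isomorphic to $\cE_2$.
\end{enumerate}
\end{lem}
\begin{proof}
The vectors $(a,c)$ and $(b,d)$ form a basis of $\mathbb{Z}^2$.
Hence a bundle whose slope lies in the open interval $(\lambda_1,\lambda_2)$
has rank at least $a+b$.
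Similarly, the rank is at least $2a+b$ for the interval $(\lambda_1,\lambda_3)$,
and at least $a+2b$ for the interval $(\lambda_3,\lambda_2)$.

Let $\cG$ be an extension of $\cE_2$ by $\cE_1$.
By (F1), the slopes of its stable summands lie in $[\lambda_1,\lambda_2]$.
If one of them lies in the open interval, then $\cG$ is stable, and so $\cG \simeq \cE_3$.
Otherwise, we have $\cG \simeq \cE_1 \oplus \cE_2$ by comparing ranks and degrees.
In this case the composite $\cE_2 \to \cG \to \cE_2$ is non-zero,
since $\Hom(\cE_2,\cE_1)=0$.
Hence it is an isomorphism, and the extension splits.

Let $\mathcal{I}$ be the image of a non-zero homomorphism $\cE_1 \to \cE_3$,
and let $\mathcal{I}'$ be its saturation.
By stability, their slopes satisfy
$\lambda_1 \leq \mu(\mathcal{I}) \leq \mu(\mathcal{I}')<\lambda_3$.
The rank of $\mathcal{I}'$ is at most $a$, so that $\mu(\mathcal{I}')=\lambda_1$.
Therefore $\mathcal{I}=\mathcal{I}'$, and it has rank $a$.
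The cokernel is then a vector bundle of rank $b$ and slope $\lambda_2$.
Its smallest slope lies in $(\lambda_3,\lambda_2]$ by the stability of $\cE_3$,
and so it equals $\lambda_2$ by the rank bound.
Hence the cokernel is isomorphic to $\cE_2$.
\end{proof}

\begin{prop}\label{tower}
There is an isomorphism
\[
 [V^{\vee *}/G_{a,b}] \simeq Y_{a,a+b}.
\]
It identifies the $K^{\times}$-torsors given by the reduced norms
on $G_{a,b}$ and on $G_{a,a+b}$.
\end{prop}
\begin{proof}
Let $T$ be the v-sheaf of exact sequences
$0 \to \cE_1 \to \cE_3 \to \cE_2 \to 0$.
The group
\[
 \widetilde{G}=(\Aut \cE_1 \times \Aut \cE_2 \times \Aut \cE_3)/K^{\times}
\]
acts on $T$.
By Lemma \ref{Farey}.1 and (F2),
the morphism $T \to V^{\vee *}$ is a torsor under $\Aut \cE_3$.
This is a normal subgroup of $\widetilde{G}$ with quotient $G_{a,b}$.
Hence $[T/\widetilde{G}] \simeq [V^{\vee *}/G_{a,b}]$.

Let $h \colon \cE_1 \to \cE_3$ be a homomorphism on $X_S$
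which is non-zero at every geometric point of $S$.
By Lemma \ref{Farey}.2, its dual is surjective on every geometric fiber, and hence on $X_S$.
Therefore the cokernel of $h$ is a vector bundle, fiberwise isomorphic to $\cE_2$.
By (F2), the morphism $T \to \BC(\sHom(\cE_1,\cE_3))^*$
is a torsor under $\Aut \cE_2$.
Since $\widetilde{G}/\Aut \cE_2=G_{a,a+b}$,
we obtain $[T/\widetilde{G}] \simeq Y_{a,a+b}$.

The two $K^{\times}$-torsors classify the isomorphisms of $\cO(1)$ with
$\det \sHom(\cE_1,\cE_2)$ and with $\det \sHom(\cE_1,\cE_3)$ respectively.
Over $T$, we have the equivariant exact sequence
\[
 0 \to \sHom(\cE_1,\cE_1) \to \sHom(\cE_1,\cE_3) \to \sHom(\cE_1,\cE_2) \to 0 .
\]
The determinant of the first term is canonically trivial.
This gives the last claim.
\end{proof}

\section{Fourier transform}\label{Four}
We begin with a convention.
Let $U$ be a locally profinite group which is an increasing union of open pro-$p$ subgroups,
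and let $\theta$ be a smooth character of $U$.
The functor $(-)_{U,\theta}$ of twisted coinvariants is a filtered colimit of direct summands.
Hence it is exact and commutes with compactly supported cohomology.
Let $\pi \colon \widetilde{Z} \to Z$ be a $U$-torsor,
and let $\cL_{\theta}$ be the rank one local system on $Z$
of functions on $\widetilde{Z}$ on which $U$ acts by $\theta$.
Integration against a Haar measure gives
$(\pi_!\Lambda)_{U,\theta} \simeq \cL_{\theta}$.
Therefore we have
\begin{equation}\label{eq:coinv}
 \RGc(Z,\mathcal{A} \otimes \cL_{\theta}) \simeq
 \RGc(\widetilde{Z},\pi^*\mathcal{A})_{U,\theta}
\end{equation}
for a sheaf $\mathcal{A}$ on $Z$, for the spaces $Z$ over $C$ considered below.

\subsubsection*{Definition of $\bV$, $\bV^{\vee}$, $\cL$ and $\FT$}

We put $G=G_{a,b}$ and
\[
 \mathbf{B}=[\ast/G], \quad \bV=[V/G], \quad \bV^{\vee}=[V^{\vee}/G].
\]
Let $f \colon \bV \to \mathbf{B}$ be the projection,
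$i$ its zero section, and $j \colon Y_{a,b} \to \bV$ the complementary open immersion.
We define $f^{\vee}$, $i^{\vee}$ and
$j^{\vee} \colon Y_{a,a+b} \to \bV^{\vee}$ similarly, using Proposition \ref{tower}.

Let $x$ be a section of $\cH$, and let $\xi$ be an extension
$0 \to \cO \to \cG \to \cH \to 0$.
By (F2), the lifts of $x$ to $\cG$ form a $K$-torsor.
It is additive in $x$ and in $\xi$, and it is $G$-equivariant.
Together with $\psi$, it defines a rank one local system $\cL$ on
$\bV \times_{\mathbf{B}} \bV^{\vee}$, which is multiplicative in each variable.
Let $\mathrm{pr}$ and $\mathrm{pr}^{\vee}$ be the projections from this product
to $\bV$ and $\bV^{\vee}$. We put
\begin{align*}
 \FT &\colon D^+(\bV^{\vee}) \to D^+(\bV);\
 \mathcal{A} \mapsto \mathrm{pr}_!(\mathrm{pr}^{\vee *}\mathcal{A} \otimes \cL), \\
 \FT' &\colon D^+(\bV) \to D^+(\bV^{\vee});\
 \mathcal{B} \mapsto \mathrm{pr}^{\vee}_!(\mathrm{pr}^*\mathcal{B} \otimes \cL^{-1}).
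\end{align*}
For $x \in V(C)$ and $\xi \in V^{\vee}(C)$, we write
$\cL_x$ and $\cL_{\xi}$ for the restrictions of $\cL$ to $V^{\vee}_C$ and $V_C$.

The next two statements are cases of the theory in \cite{ALB}.
We include proofs in the form that we need.

\begin{lem}\label{orth}
\begin{enumerate}
\item The complexes $\RGc(V_C,\Lambda)$ and $\RGc(V^{\vee}_C,\Lambda)$
are isomorphic to $\Lambda[-2]$.
\item We have $\RGc(V_C,\cL_{\xi})=0$ if $\xi \neq 0$,
and $\RGc(V^{\vee}_C,\cL_x)=0$ if $x \neq 0$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from (F3), (F4) and \eqref{eq:coinv},
since translations act trivially on the cohomology of the affine line.

Let $(P,\cL')$ be $(V_C,\cL_{\xi})$ or $(V^{\vee}_C,\cL_x)$, and put $H=\Hc^m(P,\cL')$.
We push forward the pullback of $\cL'$ by the addition along a projection $P \times P \to P$.
By the multiplicativity of $\cL'$, we obtain an isomorphism
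$H \simeq H \otimes \cL'$ of sheaves on $P$.
Let $\widetilde{P} \to P$ be the $K$-torsor defining $\cL'$.
If $\widetilde{P}$ is connected, then $H \otimes \cL'$ has no non-zero global section,
because $1-\psi(u)$ is a unit for some $u \in K$.
Hence $H=0$.

It remains to see that $\widetilde{P}$ is connected. We put $n=ab$.
In the first case, $\widetilde{P}=\BC(\cG)$ for the extension $\cG$ given by $\xi$.
We have $\cG \simeq \cO(1/(n+1))$ by Lemma \ref{Farey}.1,
so that $\widetilde{P}$ is a disc.
In the second case, $\widetilde{P}$ classifies the extensions of $\cH/x\cO$ by $\cO$.
If $n=1$, then $\cH/x\cO$ is a torsion sheaf of length one,
and $\widetilde{P}$ is an affine line.
If $n \geq 2$, then $\cH/x\cO \simeq \cO(1/(n-1))$ by Lemma \ref{Farey}.2,
and $\widetilde{P}$ is a quotient of an affine line by (F4).
\end{proof}

\begin{prop}\label{inv}
The functor $\FT$ is an equivalence.
It sends the full subcategory defined by $i^{\vee *}\mathcal{A}=0$
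onto the full subcategory defined by $f_!\mathcal{B}=0$.
\end{prop}
\begin{proof}
The stacks $\mathbf{B}$, $Y_{a,b}$ and $Y_{a,a+b}$ are covered by $\Spa C$.
By Lemma \ref{orth}, the complexes $f_!\Lambda$ and $f^{\vee}_!\Lambda$ are invertible, and
\[
 \mathrm{pr}^{\vee}_!\cL \simeq i^{\vee}_* f_!\Lambda, \quad
 \mathrm{pr}_!\cL \simeq i_* f^{\vee}_!\Lambda .
\]
By base change and the multiplicativity of $\cL$,
the kernel of $\FT' \circ \FT$ is the pullback of $\mathrm{pr}^{\vee}_!\cL$
by the difference map
$\bV^{\vee} \times_{\mathbf{B}} \bV^{\vee} \to \bV^{\vee}$.
Hence $\FT' \circ \FT$ is the tensor product with the pullback of $f_!\Lambda$.
Similarly, $\FT \circ \FT'$ is the tensor product with the pullback of $f^{\vee}_!\Lambda$.
This proves the first claim.
The second follows from $i^{\vee *} \circ \FT' \simeq f_!$.
\end{proof}

\subsection{Cohomology of annuli}
The following is an equivariant form of the vanishing of
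partially compactly supported cohomology in \cite[\S IV.5]{FS}.
It allows us to discard the zero section of $\bV$.

\begin{prop}\label{contr}
We have $f_!j_*M=0$ for every $M \in D^+(Y_{a,b})$.
\end{prop}
\begin{proof}
The morphism $Y_{a,b} \to \mathbf{B}$ is surjective and cohomologically smooth,
since its fibers are punctured discs.
It suffices to show that the pullback of $f_!j_*M$ to $Y_{a,b}$ vanishes.
For a compact open subgroup $U \subset W_{a,b}$, we put $Y_U=\Spa C/U$,
which is \'{e}tale over $Y_{a,b}$.
The stalk of an object of $D^+(Y_{a,b})$ is the colimit of its cohomology over the $Y_U$.
Hence it suffices to show that $R\Gamma(Y_U,f_!j_*M)=0$ for each $U$.

We put
\[
 P=\bV \times_{\mathbf{B}} Y_U=V_C/U, \quad P^*=V_C^*/U,
\]
where $U$ acts on both $V$ and $C$.
The formation of $j_*$ commutes with the smooth base change $Y_U \to \mathbf{B}$.
The group $U$ acts on $V$ through $\cO_D^{\times}$, and on $C$ by isometries.
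Hence the value of $\lvert t \rvert$ at the rank one generization of a point
defines a continuous map $\kappa \colon \lvert P \rvert \to [0,1)$.
The closed subsets $\{\kappa \leq r\}$ are quasi-compact,
and every quasi-compact subset of $P$ lies in one of them.
Since $P \to Y_U$ is partially proper, we obtain
\begin{equation}\label{eq:fib}
 R\Gamma(Y_U,f_!j_*M) \simeq \varinjlim_{r \to 1}\,
 \mathrm{fib} \bigl( R\Gamma(P^*,M) \to R\Gamma(\{\kappa>r\},M) \bigr).
\end{equation}

For a closed interval $I \subset (0,1)$ with end points in $\lvert C^{\times} \rvert$,
let $A_I \subset V_C^*$ be the affinoid annulus defined by $\lvert t \rvert \in I$.
Let $F'=\kac((t'))$ be a finite separable extension of $F$ of degree $e$.
Then $t$ is a unit multiple of $t'^e$ in $\kac[[t']]$.
Hence $A_I \times_{\Spd F} \Spd F'$ is an annulus with the coordinate $t'$.
The cohomology of an annulus with constant coefficients
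is the coefficient module in degrees $0$ and $1$, and zero in the other degrees.
The pullback from $F$ to $F'$ is the identity in degree $0$
and the multiplication by $e$ in degree $1$.
Since $\Lambda$ is torsion, the part of degree $1$ vanishes in the colimit over $F'$.
By the Hochschild--Serre spectral sequence, the pullback
\[
 R\Gamma(\Spd F,M) \to R\Gamma(A_I,M)
\]
is an isomorphism.
Hence the restriction from $A_I$ to $A_{I'}$ is
an isomorphism on cohomology for $I' \subset I$.
The same holds for $A_I/U$ and $A_{I'}/U$, because
$R\Gamma(A_I/U,M)=R\Gamma(U,R\Gamma(A_I,M))$ by the quasi-compactness of $A_I$.

Both $P^*$ and $\{\kappa>r\}$ are increasing unions of the open subsets $A_I/U$.
Passing to the inverse limits, we see that every term in \eqref{eq:fib} is zero.
\end{proof}

\subsection{Concentration in one degree}

\begin{prop}\label{exact}
For $N \in \Rep_{\Lambda}(W_{a,a+b})$, the complex $j^*\FT(j^{\vee}_!N)$
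is concentrated in degree $1$.
\end{prop}
\begin{proof}
We put $Z=V^{\vee *}_C$.
We have to show that $\Hc^m(Z,N \otimes \cL_x)=0$ for $m \neq 1$ and $0 \neq x \in V(C)$.

The $K^{\times}$-torsor in Proposition \ref{tower} is trivial over $V^{\vee *}$.
Hence the morphism $V^{\vee *} \to Y_{a,a+b}$ factors through $\Spa C/I_{a,a+b}$.
Since $I_{a,a+b}$ is compact, $N$ is a filtered union of
$I_{a,a+b}$-stable $R_0$-submodules of finite length.
Therefore we may replace $N$ by
an $\Fl$-local system $\cN$ of finite rank on $V^{\vee *}$.

By (F4), $Z$ is a quotient of Drinfeld's upper half plane for $K_{ab}$.
In particular, it is connected.
By Lemma \ref{orth} and excision, we have
\begin{equation}\label{eq:Z}
 \Hc^0(Z,\Fl)=0, \quad \Hc^2(Z,\Fl) \neq 0, \quad
 \Hc^2(Z,\cL_x)=0 \ \textrm{ for } x \neq 0 .
\end{equation}
The first equality shows that $Z$ is not quasi-compact.
A non-zero section of a local system on $Z$ is supported everywhere.
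Hence $\Hc^0(Z,\cN \otimes \cL_x)=0$.

The dualizing complex of $Z$ is $\omega[2]$ for a rank one local system $\omega$.
By duality, $\Hc^m(Z,\cN \otimes \cL_x)$ vanishes for $m>2$, and the dual of
$\Hc^2(Z,\cN \otimes \cL_x)$ is
\begin{equation}\label{eq:H2}
 \Hom_Z(\cL_x,\cN^{\vee} \otimes \omega).
\end{equation}
The local system $\cN$ is defined over $\ast$.
By base change, the groups $\Hc^2(Z,\cN \otimes \cL_x)$ for $x \neq 0$
are therefore the stalks of a single \'{e}tale sheaf on $V^*=\Spd F$.
This space has only one point.
Hence, if \eqref{eq:H2} is non-zero for one $x \neq 0$, it is non-zero for all $x \neq 0$.

On the other hand, the local systems $\cL_x$ on $Z$ are pairwise non-isomorphic,
by \eqref{eq:Z} and $\cL_x \otimes \cL_y^{-1} \simeq \cL_{x-y}$.
A local system of finite rank on a connected space contains only
finitely many isomorphism classes of rank one local systems.
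Since $V(C)$ is infinite, \eqref{eq:H2} is zero.
\end{proof}

\section{Morita equivalence}\label{Mor}

\subsubsection*{Definition of $\Psi_{a,b}$}

We put
\[
 \Psi_{a,b}=j^* \circ \FT \circ j^{\vee}_![1] \colon D^+(Y_{a,a+b}) \to D^+(Y_{a,b}).
\]

\begin{thm}\label{Morita}
For coprime positive integers $a$ and $b$,
the functor $\Psi_{a,b}$ induces an equivalence
$\Rep_{\Lambda}(W_{a,a+b}) \simeq \Rep_{\Lambda}(W_{a,b})$.
Consequently, there is a $\Lambda$-linear equivalence of abelian categories
\[
 \Psi \colon \Rep_{\Lambda}(W_{a,b}) \xrightarrow{\ \sim\ } \Rep_{\Lambda}(W_K).
\]
It has the following properties.
\begin{enumerate}
\item It commutes with the restriction and the extension of scalars.
\item We have $\Psi(\Lambda) \simeq \Lambda$ and
$\Psi(N \otimes \nu^*Q) \simeq \Psi(N) \otimes \nu^*Q$
for every $\Lambda$-flat smooth representation $Q$ of $K^{\times}$.
\item The $\Lambda$-module $N$ is finitely generated if and only if $\Psi(N)$ is so.
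\end{enumerate}
\end{thm}
\begin{proof}
By Proposition \ref{inv}, the functor $\FT \circ j^{\vee}_!$ is an equivalence
from $D^+(Y_{a,a+b})$ to the full subcategory $\mathcal{K} \subset D^+(\bV)$
defined by $f_!\mathcal{B}=0$.
By Proposition \ref{contr}, the functor $j_*$ takes values in $\mathcal{K}$.
For $\mathcal{B} \in \mathcal{K}$, the cone of $\mathcal{B} \to j_*j^*\mathcal{B}$
lies in $\mathcal{K}$ and has the form $i_*\mathcal{Q}$.
Then $\mathcal{Q}=f_!i_*\mathcal{Q}=0$.
Hence $j^* \colon \mathcal{K} \to D^+(Y_{a,b})$ is an equivalence with inverse $j_*$.
Therefore $\Psi_{a,b}$ is an equivalence of derived categories.

The functor $\Psi_{a,b}$ sends $D^{\geq 0}$ to $D^{\geq -1}$,
and sends the heart to the heart by Proposition \ref{exact}.
By truncation, it commutes with taking cohomology sheaves.
Since it is conservative, an object lies in the heart if and only if its image does.
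This proves the first claim.

If $(a,b) \neq (1,1)$, we may assume that $a<b$, because $W_{a,b}=W_{b,a}$.
Then $\Psi_{a,b-a}$ replaces $(a,b)$ by $(a,b-a)$.
Repeating this, we reach $(1,1)$. We define $\Psi$ to be the composite.

It suffices to check the properties for each $\Psi_{a,b}$.
It commutes with the restriction of scalars by construction.
Since it is an equivalence, it also commutes with the left adjoint of that functor.
The triangle $j^{\vee}_!\Lambda \to \Lambda \to i^{\vee}_*\Lambda$ and
Lemma \ref{orth} give $\Psi_{a,b}(\Lambda) \simeq \Lambda$.
By Proposition \ref{tower}, the sheaves $\nu^*Q$ on $Y_{a,b}$ and on $Y_{a,a+b}$
are the pullbacks of the same sheaf on $\mathbf{B}$.
Hence the second property follows from the projection formula.

Let $W$ be one of our groups, and $I=\nu^{-1}(\cO_K^{\times})$.
For $Q=\Lambda[K^{\times}/\cO_K^{\times}]$, the representation $N \otimes \nu^*Q$
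is the compact induction of $N|_I$ to $W$.
Since $I$ is compact, it is finitely generated as a representation of $W$
if and only if $N$ is finitely generated over $\Lambda$.
A representation is finitely generated if and only if
it is not a filtered union of proper subobjects,
and this condition is preserved by an equivalence.
Hence the third property follows from the second.
\end{proof}

\begin{cor}\label{ladic}
The functor $\Psi$ induces an equivalence between the categories of
$\ell$-adic representations of $W_{a,b}$ and of $W_K$.
It commutes with the twists by $\ell$-adic characters of $K^{\times}$,
and matches the stable lattices.
\end{cor}
\begin{proof}
Let $R$ be as in the definition of an $\ell$-adic representation.
A continuous representation on a finitely generated $R$-module is the same as
a system of representations $T_m \in \Rep_{R/\ell^m}(W_{a,b})$,
finitely generated over $R$, with isomorphisms $T_{m+1}/\ell^m \simeq T_m$.
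By Theorem \ref{Morita}, $\Psi$ gives an $R$-linear equivalence
between the abelian categories of such systems, compatibly with enlarging $R$.
It preserves torsion-free objects, since it is exact.
We obtain the claim by extending scalars to $\bL$.
\end{proof}

\begin{rem}
Every central division algebra $B$ over $K$ is of the form $\End(\cE_2)$
for a suitable choice in Section \ref{Ext}.
Then $B^{\times}/K^{\times}$ is a quotient of $W_{a,b}$.
Hence Theorem \ref{Morita} embeds $\Rep_{\Lambda}(B^{\times}/K^{\times})$
in $\Rep_{\Lambda}(W_K)$ as a full subcategory stable under subquotients.
In the next section we identify this embedding for $a=1$.
We do not identify it for the other pairs $(a,b)$,
and we do not claim that it is the Langlands correspondence in those cases.
\end{rem}

\section{Local Langlands correspondence}\label{LLCsec}
In this section, $D$ has invariant $1/n$, and we study the equivalence
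\[
 \Psi_n=\Psi_{1,1} \circ \Psi_{1,2} \circ \cdots \circ \Psi_{1,n-1} \colon
 \Rep_{\Lambda}(W_D) \xrightarrow{\ \sim\ } \Rep_{\Lambda}(W_K).
\]
We regard a representation of $D^{\times}$ as a representation of $W_D$ by inflation.
In Subsection \ref{ssec:Wh}, we express its image
by the cohomology of the Lubin--Tate tower.
In Subsection \ref{ssec:rec}, we deduce the reciprocity law.

\subsection{Whittaker quotient of Lubin--Tate cohomology}\label{ssec:Wh}

\subsubsection*{Definition of $\cM$, $\Gamma$, $H^m$, $U$ and $\theta$}

Let $\cM$ be the v-sheaf of homomorphisms $\cO^n \to \cO(1/n)$
which are injective at every geometric point.
The divisor of the determinant defines a morphism $\cM \to \mathrm{Div}^1=Y_{1,1}$.
Let $\cM_C$ be its fiber over $\Spa C \to \mathrm{Div}^1$.
Then $\cM_C$ is the inverse limit of the Lubin--Tate spaces
$\mathrm{LT}(\varpi^r)$ of height $n$ and full level $r$
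over the completed algebraic closure of $K$,
with their action of $\mathit{GL}_n(K) \times D^{\times} \times W_K$
(\cf \cite[\S 6]{SW}, \cite[\S IX.7]{FS}).
Here $\mathrm{LT}(\varpi^r)$ includes the quasi-isogenies of all heights.

We take $J=1+\mathfrak{p}_D^h$ with $h \geq 1$, and put
\[
 \Gamma=D^{\times}/\varpi^{\mathbb{Z}}J, \quad
 H^m=\Bigl( \varinjlim_r \Hc^m \bigl( \mathrm{LT}(\varpi^r)/\varpi^{\mathbb{Z}},
 \mathbb{Z}_{\ell} \bigr) \otimes_{\mathbb{Z}_{\ell}} R_0 \Bigr)^J .
\]
The cohomology at each level is finitely generated over $\mathbb{Z}_{\ell}$,
the action of $D^{\times}$ on it is smooth,
and it satisfies the universal coefficient sequence (\cf \cite[\S 3]{Dat}).
In particular, $H^m$ is an admissible representation of $\mathit{GL}_n(K)$ over $R_0$.

Let $U \subset \mathit{GL}_n(K)$ be the group of upper triangular unipotent matrices.
We define a character $\theta$ of $U$ by $\theta(u)=\psi(\sum_i u_{i,i+1})$.

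\begin{prop}\label{Whit}
We have an isomorphism
\[
 \Psi_n(R_0[\Gamma]) \simeq (H^{n-1})_{U,\theta}
\]
of representations of $W_K \times \Gamma$.
\end{prop}
\begin{proof}
We take $\cE_1=\cO$ at every step.
Then $Y_{1,m}$ classifies the pairs $(\cG,s)$,
where $\cG$ is fiberwise isomorphic to $\cO(1/m)$ and
$s$ is a fiberwise non-zero section of $\cG$.
The functor $\Psi_{1,m}[-1]$ is given by the correspondence
which classifies the triples $(\cG,s,s')$ with
$(\cG,s) \in Y_{1,m+1}$ and $(\cG/s\cO,s') \in Y_{1,m}$.
Its kernel is attached to $\psi$ and the $K$-torsor of lifts of $s'$ to $\cG$.

By base change, $\Psi_n[1-n]$ is given by the stack $\mathcal{Z}$
of tuples $(\cG,s_1,\ldots,s_n)$,
where $\cG$ is fiberwise isomorphic to $\cO(1/n)$,
and $s_i$ is a fiberwise non-zero section of
the successive quotient of $\cG$ by $s_1,\ldots,s_{i-1}$.
By Lemma \ref{Farey}.2 and (F2), the morphism
\[
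 [\cM/D^{\times}] \to \mathcal{Z};\
 (\cG,e_1,\ldots,e_n) \mapsto
 \bigl( \cG,(e_i \bmod e_1,\ldots,e_{i-1})_{i} \bigr)
\]
is a $U$-torsor, and it is compatible with the morphisms to $\mathrm{Div}^1$.
The tensor product of the $n-1$ kernels is the local system $\cL_{\theta}$ of this torsor.
The sheaf $\Lambda[\Gamma]$ on $[\cM/D^{\times}]$ is the direct image of $\Lambda$
from $[\cM/\varpi^{\mathbb{Z}}J]$.
Hence \eqref{eq:coinv} gives
\begin{equation}\label{eq:tors}
 \Psi_n(\Lambda[\Gamma])[1-n] \simeq
 \RGc \bigl( \cM_C/\varpi^{\mathbb{Z}}J,\Lambda \bigr)_{U,\theta}.
\end{equation}
This is equivariant for $W_K \times \Gamma$ and compatible with a change of $\Lambda$.

We put $P^m=(H^m)_{U,\theta}$ and take $\Lambda=R_0/\ell^e$.
Since $J$ is pro-$p$, the universal coefficient sequence shows that
the cohomology of \eqref{eq:tors} in degree $m$ is
an extension of $P^{m+1}[\ell^e]$ by $P^m/\ell^eP^m$.

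The $R_0$-module $P^m$ is $\ell$-adically separated.
Indeed, the bottom piece of the Bernstein--Zelevinsky filtration of $H^m$
is the tensor product of $P^m$ with the compact induction of $\theta$
to the mirabolic subgroup (\cf \cite[\S 3]{BZ}, and \cite[\S 3.1]{EH} over $R_0$).
Hence $P^m$ is isomorphic to an $R_0$-submodule of $H^m$.
Moreover, the admissible representation $H^m$ is
a direct sum of finitely generated $R_0$-modules.

By Theorem \ref{Morita}, the complex \eqref{eq:tors} is
a module of finite length placed in degree $n-1$.
Hence $P^m/\ell P^m=0$ for $m \neq n-1$, and so $P^m=0$ by separatedness.
Then we have $P^{n-1}/\ell^eP^{n-1} \simeq \Psi_n((R_0/\ell^e)[\Gamma])$ for all $e$.
A separated $R_0$-module which is finitely generated modulo $\ell$ is finitely generated.
We obtain the claim by taking the limit over $e$.
\end{proof}

\subsection{Reciprocity law}\label{ssec:rec}
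For a supercuspidal representation $\pi$ of $\mathit{GL}_m(K)$ over $\bL$,
let $\sigma(\pi)$ be its Langlands parameter.
We normalize the reciprocity map so that $\sigma(\chi)=\chi \circ \nu$
for a character $\chi$ of $K^{\times}$.
The opposite normalization replaces $\sigma(\pi)$ by its dual.
Let $\mathrm{St}_s(\pi)$ be the discrete series representation of $\mathit{GL}_{ms}(K)$
attached to the segment of length $s$ centered at $\pi$.
For an irreducible smooth representation $\rho$ of $D^{\times}$,
its Jacquet--Langlands transfer has the form
$\mathrm{JL}(\rho)=\mathrm{St}_s(\pi)$ with $ms=n$,
and every such pair $(\pi,s)$ arises from a unique $\rho$.

We use Boyer's theorem \cite{Boy} in the form of \cite[Th\'{e}or\`{e}me 4.1.2]{Dat}.
For $\rho$ factoring through $\Gamma$ with $\mathrm{JL}(\rho)=\mathrm{St}_s(\pi)$,
it says that
\begin{equation}\label{eq:Boyer}
 H^{n-1} \otimes_{R_0[\Gamma]} \rho \simeq
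 \Pi \otimes \sigma(\pi') \Bigl( \frac{s-n}{2} \Bigr)
\end{equation}
as representations of $\mathit{GL}_n(K) \times W_K$.
The parentheses on the right denote the Tate twist.
Here $\Pi$ is $\mathrm{JL}(\rho)$ or its contragredient,
and $\pi'$ is $\pi$ or its contragredient.
These alternatives depend only on the conventions for the actions
and for the reciprocity map, and not on $\rho$.

\begin{thm}\label{LLC}
\begin{enumerate}
\item Let $\rho$ be an integral irreducible smooth representation of $D^{\times}$ over $\bL$,
and write $\mathrm{JL}(\rho)=\mathrm{St}_s(\pi)$. Then we have
\[
 \Psi_n(\rho) \simeq \sigma(\pi) \Bigl( \frac{s-n}{2} \Bigr).
\]
\item Let $\sigma$ be an irreducible $\ell$-adic representation of $W_K$.
The irreducible representation $\Psi_n^{-1}(\sigma)$ of $W_D$
factors through $D^{\times}$ if and only if $\dim \sigma$ divides $n$.
\end{enumerate}
\end{thm}
\begin{proof}
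By Corollary \ref{ladic}, we may twist $\rho$ by an unramified character
and assume that it factors through some $\Gamma$.
A discrete series representation has a one-dimensional space of $(U,\theta)$-coinvariants.
By Proposition \ref{Whit} and \eqref{eq:Boyer},
the first claim holds either as stated for all $\rho$,
or with the contragredient of $\pi$ for all $\rho$.
For $\rho=\chi \circ \Nrd$, we have $\pi=\chi$ and $s=n$,
and $\Psi_n(\rho) \simeq \chi \circ \nu$ by Theorem \ref{Morita}.
Taking $\chi$ with $\chi^2 \neq 1$, we see that the claim holds as stated.

An $\ell$-adic representation of $D^{\times}$ is smooth,
since $1+\mathfrak{p}_D$ is pro-$p$.
Hence the condition in the second claim is necessary by the first claim.
Conversely, assume that $n=ms$ with $m=\dim \sigma$.
By Grothendieck's monodromy theorem, the irreducible representation $\sigma$ is smooth.
Hence $\sigma \simeq \sigma(\pi)((s-n)/2)$ for
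an integral supercuspidal representation $\pi$ of $\mathit{GL}_m(K)$.
We take $\rho$ with $\mathrm{JL}(\rho)=\mathrm{St}_s(\pi)$.
Then $\Psi_n^{-1}(\sigma) \simeq \rho$ by the first claim.
\end{proof}

\begin{cor}\label{classif}
The map $\pi \mapsto \Psi_n^{-1}(\sigma(\pi))$ is a bijection
from the isomorphism classes of integral supercuspidal representations of
the groups $\mathit{GL}_m(K)$ for all $m \geq 1$
to those of irreducible $\ell$-adic representations of $W_D$.
The image of $\pi$ is non-trivial on $\Gal(F^{\mathrm{sep}}/F)$
if and only if $m$ does not divide $n$.
\end{cor}
\begin{proof}
We combine Corollary \ref{ladic} and Theorem \ref{LLC}
with the local Langlands correspondence.
\end{proof}

\begin{cor}\label{recip}
The functor $\Psi_n$ induces an equivalence between the following categories:
\begin{enumerate}
\item the smooth representations of $D^{\times}$ on $R_0$-modules of finite length;
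\item the smooth representations of $W_K$ on $R_0$-modules of finite length
which are quotients of a continuous representation $T$,
finite free over $R_0$, such that $T \otimes_{R_0} \bL$ is
a direct sum of irreducible representations of dimensions dividing $n$.
\end{enumerate}
\end{cor}
\begin{proof}
The inflation from $D^{\times}$ to $W_D$ is fully faithful.
By Theorem \ref{Morita}, it remains to determine the essential image.

Let $N$ be an object of the first category.
The image of $\cO_D^{\times}$ in $\Aut_{R_0}(N)$ is finite,
and every element of $\Aut_{R_0}(N)$ has finite order.
Hence $D^{\times}$ acts on $N$ through a finite quotient $\Delta$,
and $N$ is a quotient of $R_0[\Delta]^{\oplus r}$ for some $r$.
Then $\Psi_n(N)$ is a quotient of $T=\Psi_n(R_0[\Delta])^{\oplus r}$,
which has the required form by Corollary \ref{ladic} and Theorem \ref{LLC}.

Conversely, let $T$ be as in the second category.
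Then $\Psi_n^{-1}(T)$ is torsion-free, and
$\Gal(F^{\mathrm{sep}}/F)$ acts trivially on $\Psi_n^{-1}(T) \otimes_{R_0} \bL$
by Theorem \ref{LLC}.
Hence it acts trivially on $\Psi_n^{-1}(T)$ and on all its quotients.
\end{proof}

\begin{rem}
Assume that $p=2$, and let $\tau$ be one of the primitive two-dimensional
representations of conductor three in \cite{IT}, twisted so as to have a stable lattice.
Then $\Psi_2^{-1}(\tau)$ is one of the representations of dimension $q+1$
of the quaternion division algebra described there.
By Theorem \ref{LLC}, the same $\tau$ gives an irreducible equivariant local system
on the punctured formal group of every height $n$.
This local system is ramified exactly when $n$ is odd.
\end{rem}

\end{document}
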